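# Absence of an adiabatic limit for Floquet Hamiltonians with dense spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hamiltonian $H+\beta V(\omega t)$ when the coupling constant $\beta$ is raised from zero over a time $1/\varepsilon$. Here $H$ has a discrete spectrum with linearly growing gaps, and $V$ is bounded, smooth and periodic. The quasi-energy spectrum is then typically dense, and Hone, Ketzmerick and Kohn predicted in 1997 that the evolution has no adiabatic limit. We prove this for a particle in a box, for almost every smooth potential and almost every frequency, with no restriction on the size of the coupling. As $\varepsilon\to0$ the quasi-energy keeps its unperturbed value while the state tends weakly to zero. No Floquet state depends continuously on $\beta$ on any interval, and the Rayleigh–Schrödinger series diverge. For a general $V$, the quasi-energy is frozen at almost every frequency for which no two quasi-energies cross exactly.

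## 1. Introduction

According to the usual description of a slowly switched periodic field, a stationary state is carried to the Floquet state which continues it [4, 18]. For finitely many levels this rests on Kato's adiabatic theorem [12], applied to the Floquet Hamiltonian. With infinitely many levels the spectrum of that operator is typically dense, and a quasi-energy curve meets infinitely many others in every interval of amplitudes.

Hone, Ketzmerick and Kohn [10] examined this situation by numerical and heuristic arguments. They concluded that Floquet states are highly irregular functions of the amplitude, that perturbation theory has zero radius of convergence, and that the wave function has no adiabatic limit, whereas the quasi-energy becomes independent of time. To our knowledge the absence of the limit has remained unproved.

The rigorous adiabatic theorems do not decide the question. Avron, Howland and Simon [3] treated dense point spectra under a condition which makes resonances ineffective. The theorems without a gap [2, 17], like the recent Floquet conjecture of [5], start from a smooth family of eigenstates. In the opposite direction, Gordon [9] and del Rio, Makarov and Simon [6] showed that dense eigenvalues are unstable under rank-one perturbations. De Roeck, Elgart and Fraas [7] proved hybridization of eigenvectors in a one-dimensional Anderson model, together with a local adiabatic theorem. For Floquet Hamiltonians, Duclos, Šťovíček and Vittot [8] showed that a single eigenvalue persists for a set of amplitudes having density one at zero, with an asymptotic Rayleigh–Schrödinger (RS) series.

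Our method comes from [8]. There the eigenvalue is treated as an independent parameter and the eigenvector equation is solved on a closed Diophantine set. The resulting function is extended off that set, an implicit equation is solved, and the solution is shown to lie in the set most of the time. We also take from [8] the observations that the critical indices are sparse and that high levels hardly move with the coupling.

In [8] this scheme serves to stay away from resonances. We use it to locate the exact centre of a resonance, by solving two implicit equations at once. The centre turns out to be either a double eigenvalue or a barrier which the quasi-energy cannot pass as $\varepsilon\to0$. No lower bound on the width of the avoided crossing is needed. Double eigenvalues are then excluded by a version of the von Neumann–Wigner argument [15].

The results are stated in Section 2. Sections 3 and 4 reduce the dynamics to a question about curves in the plane of amplitude and quasi-energy. The crossings are constructed in Sections 5 and 6, and the proofs are completed in Sections 7 and 8. Appendix A contains a normal form, and Appendix B an explicit example.

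## 2. The problem and the result

Let $H$ be self-adjoint in $\mathcal H$, with an orthonormal eigenbasis $e_n$, $n\ge1$, and eigenvalues obeying
$$cn\le E_{n+1}-E_n\le Cn. \tag{2.1}$$
Thus $|E_m-E_n|\asymp(m+n)|m-n|$. Let $V(\varphi)$ be a $2\pi$-periodic, norm-$C^\infty$ family of bounded self-adjoint operators such that
$$\sup_\varphi|\langle e_n,V^{(r)}(\varphi)e_n\rangle|\le C_r/n,\qquad r=0,1,\dots \tag{2.2}$$
Scalar products are linear in the second argument.

The Floquet Hamiltonian acts in $\mathcal K=L^2(\mathbb T,d\varphi/2\pi;\mathcal H)$ by
$$K(\beta)=K(\omega,\beta)=\omega D+H+\beta V,\qquad D=-i\partial_\varphi .$$
For $\mathbf n=(l,n)\in\mathbb Z\times\mathbb N$ put $f_{\mathbf n}=e^{il\varphi}e_n$ and $Lf_{\mathbf n}=nf_{\mathbf n}$, and let $P_{\mathbf n}$ project onto $f_{\mathbf n}$. A second index is always written $\mathbf m=(k,m)$.

A *ramp* is a function $b\in C^2[0,1]$ with $b(0)=0$ and $b'>0$ on $(0,1)$. We study
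$$i\partial_t\psi_\varepsilon=\big(H+b(\varepsilon t)V(\omega t)\big)\psi_\varepsilon,\qquad 0\le t\le1/\varepsilon. \tag{2.3}$$
Set $T=2\pi/\omega$. Let $M_\varepsilon(t)$ be the propagator from $t$ to $t+T$ when the amplitude is held at the value $b(\varepsilon t)$.

**Theorem 2.1.** *Assume (2.1) and (2.2). For almost every $\omega>0$, if all eigenvalues of $K(\beta)$ are simple for every $\beta>0$, then the following statements hold.*

1. *A family of normalized eigenvectors which is continuous on an interval of positive amplitudes has a constant eigenvalue.*
2. *For every ramp, the solution with $\psi_\varepsilon(0)=e_j$ satisfies*
$$\lim_{\varepsilon\to0}\ \sup_{0\le t\le1/\varepsilon}\big\|\big(M_\varepsilon(t)-e^{-iTE_j}\big)\psi_\varepsilon(t)\big\|=0. \tag{2.4}$$
3. *If $E_j$ is not an eigenvalue of $K(b(s))$, this solution satisfies $\psi_\varepsilon(s/\varepsilon)\to0$ weakly.*

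Now let $H=-d^2/dx^2$ on $(0,\pi)$ with Dirichlet conditions. Let $\mathcal X$ be the space of real smooth functions on $\mathbb T\times[0,\pi]$ with $\int_0^\pi V(\varphi,x)\,dx=0$ for all $\varphi$. This normalization only changes the phase of the wave function, and it implies (2.2).

Fix any $V_0\in\mathcal X$. Fix also $U_1,U_2,\ldots\in\mathcal X$ whose span is uniformly dense in $\mathcal X$ and such that $\sum_\alpha\|U_\alpha\|_{C^r}<\infty$ for all $r$. Put
$$V=V_0+\sum_\alpha\xi_\alpha U_\alpha,\qquad \xi_\alpha\ \text{independent and uniform in }[-1,1]. \tag{2.5}$$
For example, $V_0$ may be the dipole drive $(x-\pi/2)\cos\varphi$, and the random part may be analytic and arbitrarily small.

**Theorem 2.2.** *For almost every potential (2.5) and almost every $\omega>0$ the following statements hold.*

1. *No interval of positive amplitudes carries a continuous family of normalized eigenvectors of $K(\beta)$. The RS series of every eigenvector $f_{\mathbf n}$ has zero radius of convergence.*
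2. *The relation (2.4) holds for every ramp and every $j$.*
3. *There is a null set $\mathcal N\subset(0,\infty)$, containing no rational number, such that $\psi_\varepsilon(s/\varepsilon)\to0$ weakly for every initial state, every ramp and every $s>0$ with $b(s)\notin\mathcal N$.*

In (3), for a normalized state, the mean energy therefore tends to infinity. No subsequence converges in norm, whatever phase factors are inserted.

Let us compare with [8, Theorem 2.1]. For almost every $\omega$ it provides the RS coefficients of $f_{(0,j)}$ to all orders. If the second coefficient $\lambda_2$ of the eigenvalue is nonzero, it also provides a true eigenvector near $f_{(0,j)}$, with eigenvalue $E_j+\lambda_1\beta+\lambda_2\beta^2+O(\beta^3)$, for $\beta$ in a set of density one at zero. By (2.4), infinitely slow switching produces a state asymptotically orthogonal to this very Floquet state.

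Our proof gives no rate in $\varepsilon$. For one prescribed potential, such as the pure dipole drive, we do not exclude exact crossings, so only the conditional Theorem 2.1 applies. Appendix B gives an explicit monochromatic drive for which its hypothesis always holds.

## 3. Critical indices and admissible curves

In this section and the next, $\omega$ is fixed. The first lemma uses the sparseness of critical indices, as in [8, Section 5].

**Lemma 3.1.** *Suppose that $u_\nu,u'_\nu$ are bounded in the graph norm of $K(0)$ and converge weakly to $u,u'$. Then $\langle u_\nu,Vu'_\nu\rangle\to\langle u,Vu'\rangle$.*

*Proof.* Let $\Pi$ project onto the indices with $|l\omega+E_n|\le\Lambda$. There are boundedly many of them for each $n$. If two of them belong to levels $m\ne n$, then $1+|k-l|\ge c_\Lambda(m+n)$ by (2.1). By the smoothness of $V$ the corresponding matrix entry is $O((m+n)^{-2})$. Entries within one level are $O(1/n)$ by (2.2). Hence $\Pi V\Pi$ is Hilbert–Schmidt. Since $\|(1-\Pi)u_\nu\|+\|(1-\Pi)u'_\nu\|\le C/\Lambda$, it remains to let $\Lambda\to\infty$. ∎

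For $a>0$, let $\Sigma_a^\pm$ be the set of $(\beta,\theta)$ such that $K(\beta)$ has a unit eigenvector $u$ with eigenvalue $\theta$ and $\pm\langle u,Vu\rangle\ge a$. Outside this set one has a local estimate of Mourre type [14].

**Lemma 3.2.** *If $(\beta,\theta)\notin\Sigma_a^\pm$, there is $\delta>0$ such that $\pm\langle u,Vu\rangle<a$ for all unit vectors $u$ with $\|(K(\beta)-\theta)u\|\le\delta$. In particular $\Sigma_a^\pm$ is closed.*

*Proof.* Otherwise take a sequence of counterexamples with $\delta\to0$, and a weak limit $u$ of it. Then $(K(\beta)-\theta)u=0$, $\|u\|\le1$, and $\pm\langle u,Vu\rangle\ge a$ by Lemma 3.1. Normalizing $u$ gives a contradiction. ∎

A Lipschitz function $\gamma$ on a bounded open interval of positive amplitudes will be called an *admissible curve* if, for every rational $a>0$ and both signs,
$$\pm\gamma'(\beta)\le a\quad\text{for almost every $\beta$ with }(\beta,\gamma(\beta))\notin\Sigma_a^\pm. \tag{3.1}$$

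## 4. The limit $\varepsilon\to0$

Let $\psi_\varepsilon^\varphi$ solve (2.3) with $V(\omega t+\varphi)$ in place of $V(\omega t)$ and with initial value $e_j$. Set
$$\Psi(s,\varphi)=\psi_\varepsilon^{\varphi-\omega s/\varepsilon}(s/\varepsilon),\qquad K_s=K(b(s)).$$
Then $i\varepsilon\partial_s\Psi=K_s\Psi$, $\Psi(0)=f_{(0,j)}$, and $\psi_\varepsilon(t)=\Psi(\varepsilon t,\omega t)$. Duhamel's formula for $(K_s-E_j)\Psi$ gives
$$\|(K_s-E_j)\Psi(s)\|\le b(1)\|V\|. \tag{4.1}$$
Define a probability measure $\mu_\varepsilon^s$ on $\mathbb R$ and a complex measure $J_\varepsilon$ on $[0,1]\times\mathbb R$ by
$$\mu_\varepsilon^s(F)=\langle\Psi,F(K_s)\Psi\rangle,\qquad J_\varepsilon(\phi\otimes F)=\int_0^1\phi(s)\langle\Psi,F(K_s)V\Psi\rangle\,ds .$$
The total variation of $J_\varepsilon$ is at most $\|V\|$.

**Lemma 4.1.** *For $\phi\in C^1[0,1]$ and $F,G\in C_c^\infty(\mathbb R)$,*
$$\int_0^1\phi\,\langle\Psi,F(K_s)VG(K_s)\Psi\rangle\,ds=J_\varepsilon(\phi\otimes FG)+O(\varepsilon),\tag{4.2}$$
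$$\int_0^1\phi\,\langle\Psi,\partial_\beta F(K(\beta))|_{\beta=b(s)}\Psi\rangle\,ds=J_\varepsilon(\phi\otimes F')+O(\varepsilon).\tag{4.3}$$

*Proof.* Let $X(s)$ be a $C^1$ family of bounded operators and put $Y(s)=\int_0^re^{iuK_s}X(s)e^{-iuK_s}du$. Then
$$\varepsilon\frac d{ds}\langle\Psi,Y\Psi\rangle=\big\langle\Psi,\big(e^{irK_s}Xe^{-irK_s}-X\big)\Psi\big\rangle+\varepsilon\langle\Psi,Y'\Psi\rangle .$$
So the first term on the right has integral $O(\varepsilon(1+|r|)^2\|X\|_{C^1})$ over $[0,1]$.

Under the integrals we may therefore replace $e^{ir_1K_s}Ve^{ir_2K_s}$ by $e^{i(r_1+r_2)K_s}V$, with an error which is $\varepsilon$ times a polynomial in $|r_1|,|r_2|$. Both formulas now follow from the Fourier representations of $F$ and $G$ and from
$$\partial_\beta e^{irK}=i\int_0^re^{i(r-u)K}Ve^{iuK}du.\qquad∎$$

We use the superposition principle [1, Theorem 8.2.1] in the following form. Let $\mu^s$ be a weakly continuous family of probability measures on $\mathbb R$ which solves $\partial_s\mu+\partial_\theta(w\mu)=0$, with $w$ bounded and Borel. Then $\mu^s$ is the law of $\gamma(s)$ under a probability measure carried by absolutely continuous solutions of $\dot\gamma=w(s,\gamma)$.

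**Proposition 4.2.** *If every admissible curve is constant, then the conclusions (1)–(3) of Theorem 2.1 hold.*

*Proof.* (1) Eigenvectors $u,\tilde u$ at $(\beta,\theta)$ and $(\tilde\beta,\tilde\theta)$ satisfy
$$(\tilde\theta-\theta)\langle u,\tilde u\rangle=(\tilde\beta-\beta)\langle u,V\tilde u\rangle.$$
Along a continuous family the eigenvalue is thus differentiable, with derivative $\langle u,Vu\rangle$. It is an admissible curve, hence constant.

(2) The measures $\mu_\varepsilon^s$ are tight by (4.1), and $s\mapsto\mu^s_\varepsilon(F)$ is Lipschitz uniformly in $\varepsilon$. Any sequence $\varepsilon\to0$ therefore has a subsequence along which $\mu_\varepsilon^s\to\mu^s$ uniformly in $s$ and $J_\varepsilon\to J$ vaguely. Write $\mu=\mu^s\,ds$.

Apply (4.2) with $\phi\ge0$ and $F=G$ real. It shows that $J=v\mu$ with $v$ real and $|v|\le\|V\|$. With $\phi$ and $F$ of small support, Lemma 3.2 gives in addition $\pm v(s,\theta)\le a$ almost everywhere on the set where $(b(s),\theta)\notin\Sigma_a^\pm$. We set $v=0$ on a $\mu$-null set so that these inequalities hold everywhere, for all rational $a$.

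By (4.3), applied with $\phi b'$ in place of $\phi$,
$$\partial_s\mu+\partial_\theta(b'v\mu)=0,\qquad\mu^0=\delta_{E_j}.$$
The curves given by the superposition principle become admissible when they are parametrized by $\beta=b(s)$. So they are constant, and $\mu^s=\delta_{E_j}$. Consequently
$$\sup_s\big\|\big(e^{-iTK_s}-e^{-iTE_j}\big)\Psi(s)\big\|\to0. \tag{4.4}$$

It remains to remove the average over $\varphi$. Let $S(\varphi)$ be the propagator of $i\omega\partial_\varphi u=(H+b(s)V(\varphi))u$ from $0$ to $\varphi$, and put $w(\varphi)=S(\varphi)^{-1}\Psi(s,\varphi)$. The operator $e^{-iTK_s}$ is multiplication by the monodromy $S(\varphi)S(2\pi)S(\varphi)^{-1}$. So (4.4) says that
$$\varphi\mapsto\big\|\big(S(2\pi)-e^{-iTE_j}\big)w(\varphi)\big\|$$
tends to zero in $L^2(0,2\pi)$, uniformly in $s$. By (4.1), $w$ is bounded in $H^1((0,2\pi);\mathcal H)$. These functions are thus uniformly Hölder continuous, and they tend to zero uniformly. This is (2.4).

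(3) By assumption $e^{-iTE_j}$ is not an eigenvalue of $S(2\pi)$. Hence $w(\varphi_\varepsilon)\to0$ weakly for any choice of $\varphi_\varepsilon\in[0,2\pi]$. Since $S(\varphi)^*$ is strongly continuous, the same holds for $\psi_\varepsilon(s/\varepsilon)$. ∎

## 5. Reduction to two states

From now on the frequency varies. Let $(\omega,\beta)$ range over a compact rectangle in $(0,\infty)\times\mathbb R$. Countably many rectangles exhaust the half-plane. The following form of Howland's adiabatic regularization [11] is proved in Appendix A.

**Proposition 5.1.** *There is a unitary multiplication operator $\mathcal U(\varphi;\omega,\beta)$, with $\mathcal U-1$ a smooth function of $(\varphi,\omega,\beta)$ with values in the Hilbert–Schmidt class, such that*
$$\mathcal U^*K\,\mathcal U=\omega D+\mathcal E+R,\qquad\mathcal Ee_n=\mathcal E_n(\omega,\beta)e_n .$$
*The real functions $\mathcal E_n-E_n$ are $O(1/n)$ together with each of their derivatives. The operator $L^{12}RL^{12}$ is bounded and depends smoothly on $(\omega,\beta)$.*

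For an eigenvector $\psi$ of $K$ and $\tilde\psi=\m, \mathcal U^*\psi$ one has
$$\langle\tilde\psi,\partial_\beta(\mathcal E+R)\tilde\psi\rangle=\langle\psi,V\psi\rangle. \tag{5.1}$$
Indeed, differentiate $(\mathcal U^*K\mathcal U-i)^{-1}=\mathcal U^*(K-i)^{-1}\mathcal U$ and take the expectation in $\tilde\psi$. The terms containing $\partial_\beta\mathcal U$ cancel.

For $p=(\omega,\beta,\theta)$ put
$$d_{\mathbf m}(p)=k\omega+\mathcal E_m(\omega,\beta)-\theta .$$
A *regular point* is a pair $(p_0,\psi)$, with $(\omega_0,\beta_0)$ interior to the rectangle, such that:

- $\theta_0$ is a simple eigenvalue of $K(\omega_0,\beta_0)$, with unit eigenvector $\psi$;
- the slope $a_0=\langle\psi,V\psi\rangle$ is not zero;
- $|d_{\mathbf m}(p_0)|\ge m^{-2}$ for all $\mathbf m$ outside a finite set $\mathcal F$.

An *$\eta$-crossing* for this point, at a frequency $\omega$, consists of the following data:

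- a point $(\beta,\theta)$ within $\eta$ of $(\beta_0,\theta_0)$;
- an index $\mathbf n$ with $n>1/\eta$ and $|d_{\mathbf n}(\omega,\beta,\theta)|\le1$;
- vectors $\Phi,\chi$ within $\eta$ of $\psi$, and vectors $\Phi',\chi'$ within $\eta$ of $f_{\mathbf n}$;
- a number $g\in\mathbb C$ such that
$$(K(\omega,\beta)-\theta)\Phi=\bar g\,\chi',\qquad(K(\omega,\beta)-\theta)\Phi'=g\,\chi. \tag{5.2}$$

**Proposition 5.2.** *For almost every $\omega$, every regular point with $\omega_0=\omega$ has $\eta$-crossings at the frequency $\omega$ for all $\eta>0$.*

The proof occupies this section and the next. Fix a regular point. Until the end of Lemma 6.1 we work in the normal form, and write $K$, $\psi$ for $\mathcal U^*K\mathcal U$, $\mathcal U^*\psi$. Constants may depend on the regular point, but not on the small number $\rho$ or on $\mathbf n$. We always choose $\rho$ first and then take $n$ sufficiently large.

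Let $\hat d_{\mathbf m}=d_{\mathbf m}+2$ for those $\mathbf m$ which violate the Diophantine bound at $p_0$, and $\hat d_{\mathbf m}=d_{\mathbf m}$ otherwise. We take $\mathcal F$ to be exactly this set of indices. Then $|\hat d_{\mathbf m}(p_0)|\ge m^{-2}$ for all $\mathbf m$. Let $\Lambda(p)$ be the diagonal operator with entries $\hat d_{\mathbf m}(p)$, and let $P_{\mathcal F}$ project onto the indices in $\mathcal F$.

The eigenvalue equation reads $\Lambda(p_0)\psi=(2P_{\mathcal F}-R)\psi$. It shows that $\psi\in\operatorname{Dom}L^{10}$, and then that $D\psi\in\operatorname{Dom}L^8$. Hence
$$\mathcal R=L^{10}\big(R+|\psi\rangle\langle\psi|-2P_{\mathcal F}\big)L^{10}$$
is bounded and smooth in $(\omega,\beta)$.

Introduce the box
$$\mathcal B=\{p:\ |\omega-\omega_0|\le\rho^2,\ |\beta-\beta_0|\le\rho,\ |\theta-\theta_0|\le\rho\}$$
and the closed Diophantine set
$$\mathcal D_{\mathbf n}=\big\{p\in\mathcal B:\ |d_{\mathbf n}|\le\tfrac12,\ \ |\hat d_{\mathbf m}|\ge\tfrac12m^{-5}\text{ for all }\mathbf m\ne\mathbf n\big\}.$$
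With $\Lambda_{\mathbf n}=\Lambda+P_{\mathbf n}$, consider the self-adjoint operator
$$A(p)=K-\theta+|\psi\rangle\langle\psi|+P_{\mathbf n}=\Lambda_{\mathbf n}+L^{-10}\mathcal RL^{-10}.$$

**Lemma 5.3.** *Put $B=L^{-20}\Lambda_{\mathbf n}^{-1}$. On $\mathcal D_{\mathbf n}$ the operator $(1+B\mathcal R)^{-1}$ exists and is bounded and Lipschitz, uniformly in $\rho$ and $\mathbf n$. The operator $A(p)$ is injective, and for $f\in\operatorname{Dom}L^5$,*
$$A^{-1}f=\Lambda_{\mathbf n}^{-1}f-\Lambda_{\mathbf n}^{-1}L^{-10}\mathcal R(1+B\mathcal R)^{-1}L^{-10}\Lambda_{\mathbf n}^{-1}f. \tag{5.3}$$
*In particular $\|L^rA^{-1}f\|\le C\|L^{r+5}f\|$ for $0\le r\le5$.*

*Proof.* The operator $B_0=L^{-20}\Lambda(p_0)^{-1}$ is compact. If $(1+B_0\mathcal R(p_0))x=0$, then $L^{10}x$ belongs to the kernel of
$$A_0=K(\omega_0,\beta_0)-\theta_0+|\psi\rangle\langle\psi|.$$
This kernel is trivial because $\theta_0$ is simple. So $1+B_0\mathcal R(p_0)$ is invertible.

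Next, $|\hat d_{\mathbf m}(p)-\hat d_{\mathbf m}(p')|\le C(1+|k|)|p-p'|$ and $1+|k|\le C(m^2+|\hat d_{\mathbf m}|)$. The entries of $B$ therefore have Lipschitz constants $O(m^{-8})$ on $\mathcal D_{\mathbf n}$. The same estimate gives $\|B(p)-B_0\|\le C\rho+Cn^{-18}$, and the first assertion follows.

The substitution $x=L^{-10}u$ turns $Au=f$ into $(1+B\mathcal R)x=L^{-10}\Lambda_{\mathbf n}^{-1}f$. This gives the rest. ∎

Set $\chi_1=\psi$, $\chi_2=f_{\mathbf n}$, $u_j=A^{-1}\chi_j$ and $G_{ij}=\langle\chi_i,u_j\rangle$. The matrix $G$ is Hermitian, and
$$(K-\theta)u_j=\chi_j-G_{1j}\chi_1-G_{2j}\chi_2 .$$
Thus (5.2) holds, with $g=-G_{12}$, as soon as the two real equations
$$G_{11}=1,\qquad G_{22}=1 \tag{5.4}$$
are satisfied. Below, $\Delta$ denotes the increment between two points.

**Lemma 5.4.** *There are real functions $\sigma_1,\sigma_2$ on $\mathcal D_{\mathbf n}$ such that (5.4) is equivalent to*
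$$a_0(\beta-\beta_0)=\theta-\theta_0+\sigma_1(p),\qquad d_{\mathbf n}(p)=\sigma_2(p). \tag{5.5}$$
*They satisfy*
$$|\sigma_1|\le C\rho^2,\qquad|\Delta\sigma_1|\le C\rho(|\Delta\beta|+|\Delta\theta|)+C|\Delta\omega|,$$
$$|\sigma_2|\le Cn^{-18},\qquad|\Delta\sigma_2|\le Cn^{-18}|\Delta p| .$$
*At a solution, $\|u_1-\psi\|\le C\rho$ and $\|u_2-f_{\mathbf n}\|\le Cn^{-10}$.*

*Proof.* Since $A_0\psi=\psi$, we have $A(u_1-\psi)=-(A-A_0)\psi$. Moreover $\|L^5(A-A_0)\psi\|\le C\rho+Cn^{-5}\le C\rho$. Lemma 5.3 gives $\|u_1-\psi\|\le C\rho$ and $\|L^5u_1\|\le C$. The equation for $u_1$ then gives $\|Du_1\|\le C$.

Now use the identity
$$G_{11}(p)-G_{11}(p')=-\langle u_1(p'),(A(p)-A(p'))u_1(p)\rangle .$$
By (5.1) the right-hand side equals
$$\Delta\theta-a_0\Delta\beta+O\big(\rho|\Delta\beta|+\rho|\Delta\theta|+|\Delta\omega|\big).$$
The same identity with $\psi,A_0$ in place of $u_1(p'),A(p')$ gives
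$$G_{11}=1+(\theta-\theta_0)-a_0(\beta-\beta_0)+O(\rho^2).$$
We define $\sigma_1$ as this remainder.

By (5.3), $u_2=(1+d_{\mathbf n})^{-1}f_{\mathbf n}+O(n^{-10})$ and $(1+d_{\mathbf n})G_{22}=1+\sigma_2$, where
$$\sigma_2=-\frac{n^{-20}}{1+d_{\mathbf n}}\big\langle f_{\mathbf n},\mathcal R(1+B\mathcal R)^{-1}f_{\mathbf n}\big\rangle .$$
Since $d_{\mathbf n}$ has Lipschitz constant $O(n^2)$, the bounds on $\sigma_2$ follow from Lemma 5.3. ∎

## 6. The Diophantine condition at the crossing

By McShane's theorem [13], a real Lipschitz function on a subset of a metric space extends to the whole space with the same Lipschitz constant and the same bound. We extend $\sigma_1$ and $\sigma_2$ to $\mathcal B$ in this way, preserving the estimates of Lemma 5.4. If $\mathcal D_{\mathbf n}$ is empty we take both to be zero.

Put $I=(\omega_0-\rho^2,\omega_0+\rho^2)$ and $\kappa=\frac12\min(1,|a_0|)$. Consider the indices $\mathbf n$ for which the interval
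$$I_{\mathbf n}=\{\omega:\ |l\omega+E_n-\theta_0|\le\kappa\rho\}$$
is contained in $I$. For these, $|l|\asymp n^2$ and $|I_{\mathbf n}|\asymp\rho/n^2$.

For $\omega\in I_{\mathbf n}$, the solutions of (5.5) are the fixed points of
$$(\beta,\theta)\mapsto\Big(\beta_0+\frac{\theta^*-\theta_0+\sigma_1}{a_0},\ \theta^*\Big),\qquad\theta^*=l\omega+\mathcal E_n-\sigma_2 .$$
This map sends the square $|\beta-\beta_0|,|\theta-\theta_0|\le\rho$ into itself and has Lipschitz constant $O(\rho+1/n)$. So there is a unique solution $p_{\mathbf n}(\omega)$. Along it,
$$|\Delta\beta|+|\Delta\theta|\le Cn^2|\Delta\omega|,\qquad\Delta\theta=l\,\Delta\omega+O(n)|\Delta\omega|.$$
Consequently
$$\Delta d_{\mathbf m}=(k-l)\Delta\omega+O\big(n^2/m+n\big)|\Delta\omega|. \tag{6.1}$$
The point $p_{\mathbf n}(\omega)$ solves (5.4) provided it lies in $\mathcal D_{\mathbf n}$.

**Lemma 6.1.** *If $\rho$ is small enough, then for almost every $\omega\in I$ there are infinitely many $n$ such that $\omega\in I_{\mathbf n}$ and $p_{\mathbf n}(\omega)\in\mathcal D_{\mathbf n}$ for some $\mathbf n=(l,n)$.*

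*Proof.* Along the curve, $d_{\mathbf n}=O(n^{-18})$. We check the conditions for $\mathbf m\ne\mathbf n$ in three ranges.

*Low levels.* In $\mathcal B$ we have
$$|\hat d_{\mathbf m}(p)-\hat d_{\mathbf m}(p_0)|\le C\rho+C\rho^2\big(m^2+|\hat d_{\mathbf m}(p_0)|\big).$$
If $m\le M:=c\rho^{-1/2}$ with $c$ small, this is at most $\frac12|\hat d_{\mathbf m}(p_0)|$. So these conditions hold throughout $\mathcal B$. For $m>M$ we have $\hat d_{\mathbf m}=d_{\mathbf m}$.

*Levels with $|m-n|\le\sqrt n$.* Here
$$d_{\mathbf m}=(k-l)\omega+E_m-E_n+O(1/n).$$
For $m=n$ the condition is automatic. For $m\ne n$ it holds outside the set $N_n$ of those $\omega\in I$ for which
$$\operatorname{dist}(E_m-E_n,\omega\mathbb Z)<n^{-3/4}\quad\text{for some }0<|m-n|\le\sqrt n.$$
Each $m$ contributes a set of measure $O(n^{-3/4})$, so $|N_n|\le Cn^{-1/4}$.

*Remaining levels.* Let $m>M$ and $|m-n|>\sqrt n$. Suppose $|d_{\mathbf m}|\le1$ somewhere on the curve. Then $(k-l)\omega=E_n-E_m+O(1)$ at that point. For given $m$ this leaves at most $C(1+|E_m-E_n||I_{\mathbf n}|)$ values of $k$, and for them $|k-l|\asymp|E_m-E_n|$.

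The last quantity is at least $cn^{3/2}$, and at least $cn^2$ if $m\le n/2$. As $M$ is large, the first term in (6.1) dominates. So for each such $k$ the condition fails on a set of measure at most $Cm^{-5}/|E_m-E_n|$. The total proportion of $I_{\mathbf n}$ which is lost is at most
$$C\sum_{\substack{m>M\\|m-n|>\sqrt n}}m^{-5}\Big(1+\frac{n^2}{\rho|E_m-E_n|}\Big)\le\frac C\rho\sum_{m>M}m^{-9/2}\le C\rho^{3/4}\le\frac12 .$$

For fixed $n$, the intervals $I_{\mathbf n}$ are disjoint. They have length $2\kappa\rho/|l|$ and spacing comparable to $1/|l|$. Let $\Omega_n$ be the set of frequencies at which level $n$ has the required property. For every interval $I'\subset I$ we obtain
$$\liminf_n|\Omega_n\cap I'|\ge c\rho|I'|.$$
Hence $\limsup_n\Omega_n$ has relative measure at least $c\rho$ in every subinterval. By the Lebesgue density theorem it has full measure in $I$. ∎

*Proof of Proposition 5.2.* Return to the original representation by applying $\mathcal U$ to $u_1,u_2,\chi_1,\chi_2$. The operator $\mathcal U$ is norm-continuous in the parameters, and $\|(\mathcal U-1)f_{\mathbf n}\|\to0$ uniformly as $n\to\infty$. Thus Lemmas 5.4 and 6.1 give, for each regular point and each $\eta>0$, an open interval $I\ni\omega_0$ at almost every frequency of which the point has an $\eta$-crossing.

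Attach to this regular point the neighbourhood formed by the regular points whose frequency lies in $I$ and whose $(\beta,\theta)$ and eigenvector are within $\eta$ of its own. Regular points form a subset of the separable metric space $\mathbb R^3\times\mathcal K$, so countably many such neighbourhoods cover them. Outside a null set of frequencies, every regular point therefore has a $2\eta$-crossing at its own frequency. Take $\eta=1,\frac12,\frac13,\dots$ ∎

## 7. Avoided crossings are barriers

Fix a frequency as in Proposition 5.2. At a regular point take a $1/\nu$-crossing for each $\nu\in\mathbb N$, and mark its data by the subscript $\nu$.

**Lemma 7.1.** *Suppose that $0<a<a_0$ and that $g_\nu\ne0$ for large $\nu$. Then for every real sequence $h_\nu\to0$,*
$$(\beta_\nu+h_\nu,\ \theta_\nu+ah_\nu)\notin\Sigma_a^+\quad\text{for large }\nu .$$

*Proof.* Otherwise, along a subsequence, there are unit eigenvectors $u_\nu$ at these points with $\langle u_\nu,Vu_\nu\rangle\ge a$. Since $\theta_0$ is simple, we may assume that $u_\nu\to c\psi$ weakly. By Lemma 3.1, $c\ne0$. We may also assume that $\langle f_{\mathbf n_\nu},u_\nu\rangle\to y$.

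Pair the equation $(K(\beta_\nu)-\theta_\nu+h_\nu(V-a))u_\nu=0$ with $\Phi_\nu$ and with $\Phi'_\nu$, and use (5.2). The vectors $f_{\mathbf n_\nu}$ are bounded in the graph norm and tend weakly to zero, so $\langle f_{\mathbf n_\nu},Vu_\nu\rangle\to0$ by Lemma 3.1. We get
$$g_\nu\big(y+o(1)\big)+h_\nu\big(c(a_0-a)+o(1)\big)=0,$$
$$\bar g_\nu\big(c+o(1)\big)-h_\nu\big(ay+o(1)\big)=0 .$$
Normalize the nonzero vector $(g_\nu,h_\nu)$ and pass to a limit point $(g,h)\ne(0,0)$. Then $gy+hc(a_0-a)=0$ and $\bar gc=hay$. Eliminating $y$ gives
$$c\big(|g|^2+h^2a(a_0-a)\big)=0,$$
which is impossible. ∎

The same proof works for $a_0<-a<0$, with the slope $-a$ and the set $\Sigma_a^-$.

**Proposition 7.2.** *Let $\omega$ be as in Proposition 5.2. Suppose that*

(i) *for almost every $\beta>0$ all eigenvalues of $K(\beta)$ are simple;*

(ii) *at each regular point with $\beta_0>0$, every sequence of $1/\nu$-crossings has $g_\nu\ne0$ for large $\nu$.*

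*Then every admissible curve is constant.*

*Proof.* Suppose that $\gamma$ is admissible and that $\gamma'>2a$ on a set of positive measure, with $a>0$ rational. The case of a negative derivative is symmetric.

By (3.1) and (i), at almost every point of this set $\gamma(\beta)$ is a simple eigenvalue of slope at least $2a$. The set has a subset $Z$ of positive measure such that all chords of $\gamma$ with ends in $Z$ have slope at least $a$. To see this, decompose it according to the scale below which the difference quotients exceed $a$.

Since $\partial_\beta\mathcal E_m=O(1/m)$, the function $d_{\mathbf m}(\omega,\beta,\gamma(\beta))$ decreases on $Z$ at rate at least $a/2$ when $m$ is large. It is smaller than $m^{-2}$ in modulus on a subset of measure at most $4/(am^2)$, and only boundedly many $k$ can occur for each $m$. By the Borel–Cantelli lemma there is $\beta_0\in Z$ which gives a regular point, with $\theta_0=\gamma(\beta_0)$, $a_0\ge2a$ and $\gamma'(\beta_0)>2a$.

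Take the crossings at this point and put
$$F_\nu(\beta)=\gamma(\beta)-\theta_\nu-a(\beta-\beta_\nu).$$
We have $F_\nu(\beta_0)\to0$ and $\gamma'(\beta_0)>a$. So there are $\delta_\nu\to0$ with $F_\nu(\beta_0-\delta_\nu)<0<F_\nu(\beta_0+\delta_\nu)$ for large $\nu$.

Let $\beta_\nu+h_\nu$ be the largest zero of $F_\nu$ between these two points. Then $h_\nu\to0$. By Lemma 7.1 the corresponding point of the curve lies outside the closed set $\Sigma_a^+$. By (3.1), $F_\nu$ is nonincreasing near this zero. But $F_\nu$ is positive immediately to its right, a contradiction. ∎

*Proof of Theorem 2.1.* If $g_\nu=0$ for a large $\nu$, then $\Phi_\nu$ and $\Phi'_\nu$ are independent eigenvectors with the same eigenvalue. Simplicity for all $\beta>0$ therefore implies both (i) and (ii). Apply Propositions 7.2 and 4.2. ∎

## 8. Typical potentials, completion of the proof

Let $H$ and $V$ now be as in Theorem 2.2. For two vectors $\psi_1,\psi_2$ and a bounded operator $X$, write $[X]$ for the matrix $(\langle\psi_i,X\psi_j\rangle)$. We use the following consequence of the density of the $U_\alpha$: an integrable function annihilated by all $U_\alpha$ depends only on $\varphi$.

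**Lemma 8.1.** *Fix $\omega$. Each of the following events has probability zero:*

(a) *for some $\beta>0$ and some $\alpha$, there are two eigenvectors of $K(\beta)$ with the same eigenvalue such that $[1],[V],[U_\alpha]$ are linearly independent;*

(b) *for a given $\beta>0$, the operator $K(\beta)$ has a multiple eigenvalue;*

(c) *for given $\beta_1\ne\beta_2$ in $[0,\infty)$, the operators $K(\beta_1)$ and $K(\beta_2)$ have a common eigenvalue.*

*The events are Borel jointly in $\xi$, $\omega$ and the given amplitudes.*

*Proof.* (a) Choose $\alpha$, an integer $N$, a rational $\delta>0$, and vectors $\chi_1,\chi_2$ and a potential $V_*$ from fixed countable dense sets. Retain only the choices with the following property: the three matrices
$$(\langle\psi_i,X\psi'_j\rangle),\qquad X=1,\ V,\ U_\alpha,$$
are independent whenever $\psi_i,\psi'_i$ are within $\delta$ of $\chi_i$ and $\|V-V_*\|_\infty\le\delta$.

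For each such choice, consider the set of $\xi$ for which $\|V-V_*\|_\infty\le\delta$ and there are $\beta\in[1/N,N]$, $|\theta|\le N$ and $\psi_i\in\ker(K(\beta)-\theta)$ with $\|\psi_i-\chi_i\|\le\delta$. The event is the union of these countably many sets. By passing to weak limits of eigenvectors we see that each of them is closed, also jointly in $\omega$.

Suppose $V$ and $V+cU_\alpha$ belong to the same set, and mark the data of the second by primes. Self-adjointness gives
$$\big\langle\psi_i,\big((\beta'-\beta)V+\beta'cU_\alpha-(\theta'-\theta)\big)\psi'_j\big\rangle=0,\qquad i,j=1,2.$$
Hence $c=0$. The set meets each line in the direction $\xi_\alpha$ at most once, so it is null by Fubini's theorem.

(b) Now $\beta'=\beta$, and the same argument applies once we know that some $[U_\alpha]$ is independent of $[1]$. Take $\psi_1,\psi_2$ orthonormal. If every $[U_\alpha]$ were scalar, then $\bar\psi_1\psi_2$ and $|\psi_1|^2-|\psi_2|^2$ would depend only on $\varphi$. By unitarity of the propagator, $\langle\psi_i(\varphi),\psi_j(\varphi)\rangle=\delta_{ij}$ for all $\varphi$. So both functions would vanish, and then $\psi_1=\psi_2=0$.

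(c) Let $\psi_i$ be a unit eigenvector of $K(\beta_i)$. The identities used in (a) are replaced by
$$\beta_ic\,\langle\psi_i,U_\alpha\psi'_i\rangle=(\theta'-\theta)\langle\psi_i,\psi'_i\rangle,\qquad i=1,2.$$
It suffices to find $\alpha$ with $\beta_1\langle\psi_1,U_\alpha\psi_1\rangle\ne\beta_2\langle\psi_2,U_\alpha\psi_2\rangle$. If there were none, $\beta_1|\psi_1|^2-\beta_2|\psi_2|^2$ would depend only on $\varphi$. It would then equal the nonzero constant $(\beta_1-\beta_2)/\pi$.

This contradicts the boundary condition. Indeed, for $\psi=\sum_le^{il\varphi}\psi^{(l)}(x)$ in $\operatorname{Dom}K$,
$$\sup_x|\psi^{(l)}(x)|^2\le C\big(\|\psi^{(l)}\|^2+\|(H+l\omega)\psi^{(l)}\|^2\big),$$
because $\sum_n(1+(l\omega+n^2)^2)^{-1}$ is bounded in $l$. So $\sum_l|\psi^{(l)}(x)|^2$ converges uniformly, and $\int|\psi(\varphi,x)|^2d\varphi\to0$ as $x\to0$. ∎

**Lemma 8.2.** *If the event* (a) *does not occur, then condition* (ii) *of Proposition 7.2 holds.*

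*Proof.* Suppose that $g_\nu=0$ along a subsequence, and form the matrices with the pair of eigenvectors $\Phi_\nu,\Phi'_\nu$. By Lemma 3.1,
$$[1]\to\operatorname{diag}(1,1),\qquad[V]\to\operatorname{diag}(a_0,0),\qquad a_0\neq0 .$$

Choose a smooth function $\zeta$ with $\langle\psi,\zeta\rangle\ne0$. Let $U^{(\nu)}\in\mathcal X$ be $\operatorname{Re}(\zeta\bar f_{\mathbf n_\nu})$ minus its mean in $x$. These potentials are uniformly bounded, and the subtracted mean tends to zero uniformly.

We have $f_{\mathbf n}=\sqrt{2/\pi}\,e^{il\varphi}\sin nx$ and $l_\nu\to-\infty$. Hence $|f_{\mathbf n_\nu}|^2\to1/\pi$ and $f_{\mathbf n_\nu}^2\to0$ weak-$*$ in $L^\infty$. It follows that
$$\langle\Phi_\nu,U^{(\nu)}\Phi'_\nu\rangle\to\frac1{2\pi}\langle\psi,\zeta\rangle\ne0 .$$
So $[1],[V],[U^{(\nu)}]$ are independent for large $\nu$. By density the same is true with some $U_\alpha$ in place of $U^{(\nu)}$, which is the event (a). ∎

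*Proof of Theorem 2.2.* By Lemma 8.1 and Fubini's theorem, for almost every $\xi$ and almost every $\omega$:

- the event (a) does not occur;
- the eigenvalues of $K(\beta)$ are simple for almost every $\beta$;
- $K(\beta)$ and $K(0)$ have no common eigenvalue for almost every $\beta$;
- no two distinct nonnegative rational amplitudes have a common eigenvalue.

Remove also the null set of frequencies in Proposition 5.2. By Lemma 8.2 and Proposition 7.2 all admissible curves are constant, so Proposition 4.2 applies. This gives (2).

A continuous family of normalized eigenvectors would have a constant eigenvalue, which the last item excludes. If the RS series of an eigenvector had a positive radius of convergence, so would the series of its eigenvalue. Since $K$ is closed, their sums would form such a family. This proves (1).

Finally, let $\mathcal N$ be the set of $\beta>0$ for which $K(\beta)$ and $K(0)$ have a common eigenvalue. It is null and contains no rational number. Proposition 4.2 gives (3) for each initial state $e_j$. Linearity and unitarity extend it to all initial states. ∎

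## Appendix A. The normal form

We prove Proposition 5.1. Every estimate $O(n^{-r})$ below is uniform and holds also for each derivative in $(\varphi,\omega,\beta)$. Put $K^0=\omega D+H$.

*Approximate Floquet states.* Let $\Gamma_n$ be the reduced resolvent of $H$ at $E_n$, so that $\|\Gamma_n\|\le C/n$. Starting from $y^0=0$, define
$$z^r=\beta\langle e_n,V(e_n+y^r)\rangle,\qquad y^{r+1}=-\Gamma_n\big(\beta V(e_n+y^r)+\omega Dy^r-z^ry^r\big).$$
By (2.2) and induction, $y^r$ and $z^r$ are $O(1/n)$, and the expression in parentheses changes by $O(n^{-r})$ at step $r$. Therefore
$$(K-E_n-z^r)(e_n+y^r)=(H-E_n)(y^r-y^{r+1})=O(n^{-r}).$$

For $n>N$ put $y_n=y^{30}$ and $z_n=z^{30}$. For $n\le N$ put both equal to zero. Let $We_n=e_n+y_n$ and $Z=\operatorname{diag}(z_n)$. If $N$ is large, $W-1$ has small Hilbert–Schmidt norm, and
$$KW=W(K^0+Z)+R_0,$$
where the $n$th column of $R_0$ has norm $O(n^{-30})$.

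In particular $W$ has a bounded commutator with $K^0$. So have $W^*$ and, by the Neumann series, $(W^*)^{-1}$. All three preserve $\operatorname{Dom}K$. Taking adjoints gives
$$W^*K(W^*)^{-1}=K^0+\bar Z+Q,\qquad Q=R_0^*(W^*)^{-1}.$$
The $n$th row of $Q$ has norm $O(n^{-30})$.

*Orthonormalization.* Let $\mathcal T$ keep the entries of a matrix above the diagonal and half of those on it. The equation
$$X=\mathcal T(W^*W-1-XX^*)$$
is solved by contraction in the Hilbert–Schmidt class, smoothly in all parameters. Then $\Xi=1+X$ is upper triangular with a positive diagonal, and $\Xi\Xi^*=W^*W$. Hence $\mathcal U_1=(W^*)^{-1}\Xi$ is unitary.

The operator $\Xi$ preserves the smooth functions involving finitely many levels. On this space,
$$\mathcal U_1^*K\mathcal U_1=\Xi^{-1}(K^0+\bar Z+Q)\Xi=\omega D+\mathcal M(\varphi),$$
with a Hermitian matrix $\mathcal M$.

The contribution of $K^0+\bar Z$ to $\mathcal M$ is upper triangular, and its diagonal has real part $E_n+\operatorname{Re}z_n$. Since $\Xi^{-1}$ is upper triangular, the $n$th row of $\Xi^{-1}Q\Xi$ has norm $O(n^{-29})$. By hermiticity,
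$$\mathcal M_{mn}=(E_n+\operatorname{Re}z_n)\delta_{mn}+O\big(\max(m,n)^{-29}\big).$$
The space just used is a core for the operator $\omega D+\mathcal M$ so described. The identity therefore holds between self-adjoint operators.

Finally let $\langle z_n\rangle$ be the mean of $\operatorname{Re}z_n$ over $\varphi$, and set $\mathcal E_n=E_n+\langle z_n\rangle$ and
$$\mathcal U=\mathcal U_1\operatorname{diag}\exp\Big(-\frac i\omega\int_0^\varphi\big(\operatorname{Re}z_n-\langle z_n\rangle\big)\,d\varphi'\Big).$$
The diagonal factor is $1+O(1/n)$, and it removes the $\varphi$-dependence of the leading diagonal. The entries of $L^{12}RL^{12}$ are $O(\max(m,n)^{-5})$, so this operator is bounded and smooth. ∎

## Appendix B. An explicit drive without crossings

Let $H$ obey (2.1). Take $\chi\in\operatorname{Dom}H$ with $\langle e_n,\chi\rangle\ne0$ for all $n$. Put $\zeta=(H+i)\chi$ and
$$V(\varphi)=e^{i\varphi}|\zeta\rangle\langle\chi|+e^{-i\varphi}|\chi\rangle\langle\zeta| .$$
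Condition (2.2) holds. The Floquet Hamiltonian has rank-one hopping between neighbouring harmonics, and we use the usual transfer argument for such one-channel operators; compare [16].

**Proposition B.1.** *For all $\omega>0$ and $\beta\ne0$, every eigenvalue of $K(\beta)$ is simple.*

*Proof.* For real $E\notin\operatorname{Spec}H$,
$$\langle\chi,(H-E)^{-1}\zeta\rangle=\|\chi\|^2+(E+i)\langle\chi,(H-E)^{-1}\chi\rangle\ne0, \tag{B.1}$$
as one sees by taking the imaginary part first.

For an eigenvector $\sum_le^{il\varphi}\psi_l$ put $x_l=\langle\chi,\psi_l\rangle$ and $y_l=\langle\zeta,\psi_l\rangle$. Then
$$(H+l\omega-\theta)\psi_l=-\beta(x_{l-1}\zeta+y_{l+1}\chi).$$
For two eigenvectors with the same eigenvalue, Green's identity shows that $\bar x_ly'_{l+1}-\bar y_{l+1}x'_l$ does not depend on $l$. It tends to zero, so it vanishes. The map $\psi\mapsto(x_0,y_1)$ on the eigenspace thus has rank at most one.

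Suppose that $(x_0,y_1)=0$. Then
$$(H+\omega-\theta)\psi_1=-\beta y_2\chi,\qquad\langle\zeta,\psi_1\rangle=0.$$
If $\theta-\omega\notin\operatorname{Spec}H$, then (B.1) gives $y_2=0$ and $\psi_1=0$. If $\theta-\omega=E_n$, the same follows from $\langle e_n,\chi\rangle\ne0$ and $\langle e_n,\zeta\rangle\ne0$. So $(x_1,y_2)=0$. Iterating, and arguing likewise for decreasing $l$, we get $\psi=0$. ∎

Theorem 2.1 therefore applies to this drive at almost every frequency. The coefficient $\lambda_2$ is here a meromorphic function of $\omega$ which has poles, so it is nonzero almost everywhere. Hence the RS series of the eigenvectors diverge, and slow switching does not produce the Floquet states of [8].

## References

1. L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
2. J. E. Avron, A. Elgart, Adiabatic theorem without a gap condition, *Commun. Math. Phys.* 203 (1999), 445–463.
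3. J. E. Avron, J. S. Howland, B. Simon, Adiabatic theorems for dense point spectra, *Commun. Math. Phys.* 128 (1990), 497–507.
4. H. P. Breuer, M. Holthaus, Adiabatic processes in the ionization of highly excited hydrogen atoms, *Z. Phys. D* 11 (1989), 1–14.
5. V. Y. Chernyak, J. R. Klein, The geometry of Floquet states, arXiv:2610.38845.
6. R. del Rio, N. Makarov, B. Simon, Operators with singular continuous spectrum II. Rank one operators, *Commun. Math. Phys.* 165 (1994), 59–67.
7. W. De Roeck, A. Elgart, M. Fraas, Derivation of Kubo's formula for disordered systems at zero temperature, *Invent. Math.* 235 (2024), 489–568.
8. P. Duclos, P. Šťovíček, M. Vittot, Perturbation of an eigen-value from a dense point spectrum: a general Floquet Hamiltonian, arXiv:physics/9712006.
9. A. Ya. Gordon, Pure point spectrum under 1-parameter perturbations and instability of Anderson localization, *Commun. Math. Phys.* 164 (1994), 489–505.
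10. D. W. Hone, R. Ketzmerick, W. Kohn, Time-dependent Floquet theory and absence of an adiabatic limit, *Phys. Rev. A* 56 (1997), 4045–4054.
11. J. S. Howland, Floquet operators with singular spectrum I, II, *Ann. Inst. H. Poincaré Phys. Théor.* (1989), 309–323, 325–334.
12. T. Kato, On the adiabatic theorem of quantum mechanics, *J. Phys. Soc. Japan* 5 (1950), 435–439.
13. E. J. McShane, Extension of range of functions, *Bull. Amer. Math. Soc.* 40 (1934), 837–842.
14. E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, *Commun. Math. Phys.* 78 (1981), 391–408.
15. J. von Neumann, E. Wigner, Über das Verhalten von Eigenwerten bei adiabatischen Prozessen, *Phys. Z.* 30 (1929), 467–470.
16. C. Sadel, Spectral theory of one-channel operators and application to absolutely continuous spectrum for Anderson type models, *J. Funct. Anal.* 274 (2018), 2205–2244.
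17. S. Teufel, A note on the adiabatic theorem without gap condition, *Lett. Math. Phys.* 58 (2001), 261–266.
18. P. Weinberg, M. Bukov, L. D'Alessio, A. Polkovnikov, S. Vajna, M. Kolodrubetz, Adiabatic perturbation theory and geometry of periodically-driven systems, *Phys. Rep.* 688 (2017), 1–35.
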